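\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\pr}{P}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\aut}{aut}
\newcommand{\PHI}{\boldsymbol{\Phi}}
\newcommand{\G}{\boldsymbol{G}}
\newcommand{\HH}{\boldsymbol{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Po}{\mathrm{Po}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\asat}{\alpha_{\mathrm{sat}}}
\newcommand{\bck}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{The number of satisfying assignments of random $k$-SAT formulas is asymptotically log-normal}
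\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $\PHI$ be a uniformly random $k$-SAT formula with $n$ variables and $\lfloor\alpha n\rfloor$ clauses.
For every $k\geq3$ and every density $\alpha$ below the satisfiability threshold we prove that the logarithm of the number of satisfying assignments obeys a central limit theorem, with fluctuations of order $\sqrt n$.

\hfill MSC: 60C05, 05C80, 60F05.
\end{abstract}

\section{Introduction}

\noindent
Once a random constraint satisfaction problem is known to have solutions, the next question is how many there are.
For random regular $k$-SAT with large $k$, Coja-Oghlan and Wormald~\cite{CW} found the limiting distribution of the number of solutions almost up to the threshold.
They split the count according to the statistics of local truth value patterns, and showed that its fluctuations are accounted for by the numbers of short cycles.
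In the standard uniform model the method of moments, on which their proof rests, breaks down.
There a limit law has been obtained for $k=2$~\cite{2SAT}, by way of a correlation decay property.
For $k\geq3$ correlation decay is expected to fail well below the threshold, and the limiting distribution has remained open.

In this paper we determine it, for every $k\geq3$ and throughout the satisfiable phase.
We keep the second idea of~\cite{CW} in broad terms, but apply it to the logarithm of the count, with small trees in the role of short cycles.
Let $\PHI=\PHI_{n,m}$ consist of $m$ independent clauses over the variables $x_1,\ldots,x_n$, each of which has $k$ distinct uniformly random variables and uniformly random signs.
Let $Z(\PHI)$ be its number of satisfying assignments.
There is a threshold $\asat=\asat(k)$ such that $\PHI_{n,\lfloor\alpha n\rfloor}$ is satisfiable with high probability (w.h.p.) if $\alpha<\asat$, and unsatisfiable w.h.p.\ if $\alpha>\asat$.
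This is due to Ding, Sly and Sun~\cite{DSS} for large $k$ and to Carenini~\cite{Carenini} for all $k\geq3$; see also~\cite{OAIsat}.

\begin{theorem}\label{Thm_main}
Let $k\geq3$, $0<\alpha<\asat(k)$ and $m=\lfloor\alpha n\rfloor$, and let $z_n$ be a median of $\ln Z(\PHI)$.
There is a number $\tau=\tau(k,\alpha)\in(0,\infty)$ such that
\[
\frac{\ln Z(\PHI)-z_n}{\sqrt n}\ \longrightarrow\ \mathcal N(0,\tau^2)\qquad\mbox{in distribution as }n\to\infty.
\]
\end{theorem}

\noindent
The proof also identifies the leading order.
Let $f_\beta(\alpha)$ be the limiting free energy at inverse temperature $\beta$, defined in (\ref{eqf}) below.

\begin{corollary}\label{Cor_main}
Under the same assumptions, $n^{-1}\ln Z(\PHI)\to\lim_{\beta\to\infty}f_\beta(\alpha)$ in probability.
\end{corollary}

\noindent
The theorem covers the densities at which the solution space is predicted to be clustered, frozen or condensed.
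The variance $\tau^2$ is given by a convergent series over trees, see (\ref{eqtau}).
We do not evaluate this series in closed form, and we make no claim about $\alpha=\asat$.

\subsection*{Related work}
Small subgraph conditioning goes back to Robinson and Wormald~\cite{RW}.
Besides~\cite{CW}, it has been applied to a large class of symmetric constraint satisfaction problems below condensation~\cite{CKM}, where $\ln Z$ has bounded fluctuations.
Uniformly random $k$-SAT lacks the required symmetry.
The closest predecessor of Theorem~\ref{Thm_main} is the central limit theorem for random $2$-SAT of Chatterjee, Coja-Oghlan, M\"uller, Riddlesden, Rolvien, Zakharov and Zhu~\cite{2SAT}, whose proof relies on Gibbs uniqueness and Unit Clause Propagation.
Cao~\cite{Cao} proved central limit theorems for optimisation problems with long-range independence, and~\cite{Ising} treats the Ising model.

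For $k\geq3$ the earlier results that we know of concern the exponential order of the count.
Montanari and Shah~\cite{MS} counted nearly satisfying assignments at low densities, and Abbe and Montanari~\cite{AM} studied the concentration of $n^{-1}\ln Z$.
Bayati, Gamarnik and Tetali~\cite{BGT} showed that the free energy at positive temperature converges.
Its limit was recently identified with the M\'ezard--Parisi formula~\cite{OAImp,Pan1}, and Panchenko~\cite{Pan2} treats the zero-temperature formula and the threshold.
We do not use these formulas.

Several of our tools are borrowed.
The interpolation inequality is that of~\cite{FL,PT,BGT}.
That it yields concavity in the local composition of a random graph was observed by Salez~\cite{Salez}.
The expansion into centred subgraph counts follows Janson~\cite{Janson}.
Extracting information on a Gibbs measure by varying the strength of a local perturbation is a familiar device, see for instance~\cite{BP,OAImp}.
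Here no perturbation is added: we use chains of clauses that the formula already contains.
The main difficulty is that one clause can destroy almost all solutions.
We overcome it by showing that the logarithms of the marginal probabilities have bounded moments at every density below $\asat$.

\subsection*{Notation and preliminaries}
We fix $k\geq3$ and $0<\alpha<\asat$ and assume that $n$ is large.
Implied constants may depend on $k$, $\alpha$ and any fixed formula under consideration.
An event holds {\em with overwhelming probability} (w.o.p.) if it fails with probability smaller than every power of $1/n$.
We write $\avg$ for a uniform average, and $1$ and $-1$ for `true' and `false'.

A {\em clause} is a non-empty tuple of at most $k$ literals, and a {\em formula} is a finite multiset of clauses.
We write $|\Phi|$ for the number of clauses and $\Phi+\Xi$ for the multiset union.
A {\em tree} is a non-empty formula with clauses of length $k$ whose factor graph is a tree.
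A {\em forest} is a disjoint union of trees and isolated variables.
If $H$ has $v(H)$ variables and clauses of length $k$, put
\[\chi(H)=v(H)-(k-1)|H|.\]
This quantity is additive over components. A tree has $\chi=1$, and a connected formula with a cycle has $\chi\leq0$.
The letter $\ph$ always denotes an injective map from the variables of a fixed formula $H$ to $\{x_1,\ldots,x_n\}$, and $\ph H$ is the image of $H$.

For $\beta>0$ let $b=1-e^{-\beta}$, let $\mathrm{viol}_\Phi(\sigma)$ be the number of clauses that the assignment $\sigma$ violates, and set
\[
w_{\beta,\Phi}(\sigma)=e^{-\beta\,\mathrm{viol}_\Phi(\sigma)},\qquad Z_\beta(\Phi)=\sum_\sigma w_{\beta,\Phi}(\sigma),\qquad F_\beta(\Phi)=\ln Z_\beta(\Phi).
\]
We write $\bck{\,\cdot\,}_\Phi$ for the average under the Gibbs measure $w_{\beta,\Phi}/Z_\beta(\Phi)$, and $\mu_\Phi(\ell)$ for the probability that the literal $\ell$ is true under it.
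Let
\[h_\ell(\Phi)=\min\{\beta,-\ln\mu_\Phi(\ell)\}.\]
The {\em cost} of adding a clause $a$ satisfies
\begin{equation}\label{eqcost}
0\leq F_\beta(\Phi)-F_\beta(\Phi+a)\leq\min_{\ell\in a}h_\ell(\Phi)\leq\beta.
\end{equation}

We mostly work with a Poissonised formula.
Let $\cA$ be the set of all $k$-tuples of literals on distinct variables, and let $p=\alpha n/|\cA|\sim\alpha2^{-k}n^{1-k}$.
The formula $\G$ contains each $a\in\cA$ with an independent $\Po(p)$ multiplicity $\G(a)$.
For a function $g$ of a formula let $D_ag(\Phi)=g(\Phi+a)-g(\Phi)$, and let $D_H=\prod_{a\in H}D_a$ for a multiset $H$.
We use the following standard facts; see~\cite[Chapters 4, 18 and 19]{LP} and~\cite{JLR}.
\begin{description}
\item[P1] (Mecke's formula.) For distinct $a_1,\ldots,a_j\in\cA$ we have
$\E[g(\G)\prod_i\G(a_i)]=p^j\E g(\G+a_1+\cdots+a_j)$.
The derivative of $\E g(\G)$ with respect to the intensity of $a$ is $\E D_ag(\G)$.
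\item[P2] Every square-integrable $g$ has an orthogonal expansion $g(\G)=\sum_H\E[D_Hg(\G)]\,\cC_H/H!$ over the multisets $H$ of elements of $\cA$.
Here $H!$ is the product of the factorials of the multiplicities, $\E\cC_H^2=H!\,p^{|H|}$, and $\cC_H=\prod_{a\in H}(\G(a)-p)$ if $H$ has no repeated clause.
If $g^{[i]}$ is the sum of the terms with $|H|=i$, then
\begin{equation}\label{eqlevels}
p^j\sum_{a_1,\ldots,a_j\in\cA}\E(D_{a_1}\cdots D_{a_j}g)^2=\sum_{i\geq j}i(i-1)\cdots(i-j+1)\E(g^{[i]})^2.
\end{equation}
In particular $\Var g\leq p\sum_a\E(D_ag)^2$. We say that $g$ has {\em degree at most $L$} if $g^{[i]}=0$ for all $i>L$.
\item[P3] If $|D_ag|=O(n^{1/10})$ uniformly, then for each fixed $\eps>0$ we have $|g(\G)-\E g(\G)|\leq\eps n$ w.o.p., by the Azuma and Chernoff inequalities.
In particular, the number of isolated variables of $\G$ is within $\eps n$ of $e^{-k\alpha}n$ w.o.p.
\item[P4] The number $\sum_\ph\prod_{a\in\ph T}\G(a)$ of {\em embeddings} of a fixed tree $T$ has mean $\Theta(n)$ and variance $O(n)$.
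The number of embeddings through a given variable has bounded moments, also after a given clause has been added to $\G$.
\end{description}

\section{Overview}\label{Sec_overview}

\noindent
Small subgraph conditioning asserts that almost no variance is left once the counts of small substructures are known.
We are going to prove this for $\ln Z$ and the counts of small trees.
Since $Z$ may vanish, we first soften the clauses.
By~\cite{BGT}, or by Lemma~\ref{Lem_int} below, the limit
\begin{equation}\label{eqf}
f_\beta(\alpha)=\lim_{n\to\infty}n^{-1}\E F_\beta(\G)
\end{equation}
exists for every $\beta>0$ and every density. It is non-increasing in both arguments.
Because $F_\beta\geq0$ for satisfiable formulas, {\bf P3} gives
\begin{equation}\label{eqsat}
0\leq f_\beta(\alpha')\leq\ln2\qquad\mbox{for all }\beta>0,\ \alpha'<\asat.
\end{equation}
This is the only way in which the assumption $\alpha<\asat$ enters. Put $f_\infty=\lim_{\beta\to\infty}f_\beta(\alpha)$.

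The first step is to split the partition function according to a local pattern statistic.
Let $S$ be a tree or a single variable, let $x$ be a variable of $S$ and let $j\geq1$.
Attach to $S$ the {\em chain} of $j$ clauses
\[(y_{i-1},y_i,z_{i,1},\ldots,z_{i,k-2})\qquad(1\leq i\leq j),\]
in which all literals are positive, $y_0=x$, and all other variables are new.
We call the resulting tree $\Gamma$ a {\em probe}, and denote the set of new variables by $I$.
The probe is {\em pendant} if $S$ is a single variable.
Define
\begin{equation}\label{eqN}
N(\sigma)=\sum_\ph\one\{\ph(I)\mbox{ is isolated in }\G-\ph\Gamma\}\,\one\{\sigma(\ph(x))=1\}\prod_{a\in\ph\Gamma}\G(a).
\end{equation}
Thus $N(\sigma)$ counts the embeddings of $\Gamma$ whose chain dangles freely from a variable that $\sigma$ sets to true.
The following proposition, proved in Section~\ref{Sec_int}, says that only the assignments with $N(\sigma)\approx cn$ contribute to $Z_\beta$.
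It is essential that $\theta$ does not depend on $\beta$.

\begin{proposition}\label{Prop_pattern}
For every probe $\Gamma$ and every $\delta>0$ there is $\theta\in(0,1]$ with the following property.
For every fixed $\beta\geq1$ there is a number $c$ such that, for both signs,
\[
\limsup_{n\to\infty}\frac1n\E\ln\sum_\sigma w_{\beta,\G}(\sigma)\exp\big(\pm\theta(N(\sigma)-cn)\big)\leq f_\beta(\alpha)+\theta\delta.
\]
\end{proposition}

A chain acts on its end variable like an external field.
Hence the statistics $N$ for chains of different lengths determine the distribution of the marginals.
In Section~\ref{Sec_marg} we use this to bound the tails of $h_\ell$, which lets us pass to hard clauses.
Let
\[\beta_n=n^{1/10},\qquad F=F_{\beta_n}.\]

\begin{proposition}\label{Prop_hard}
At $\beta=\beta_n$ the following hold.
\begin{enumerate}
\item[(i)] $n^{-1}\E F(\G)\to f_\infty$.
\item[(ii)] $Z(\G)/Z_{\beta_n}(\G)\to1$ in probability.
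\item[(iii)] $\avg_\ell\E[h_\ell(\G+\Xi)^4]=O(2^{|\Xi|})$, uniformly over all deterministic formulas $\Xi$.
\end{enumerate}
\end{proposition}

Next we study the effect of inserting a tree at a random position.
This effect need not be concentrated. What we require is that it be uncorrelated with subformula counts.
Call a sequence $Y=Y_n(\G)$ of random variables {\em tame with limit $y$} if for every $L$
\[
\sup\big\{|\E[g\cdot(Y-y)]|:\ g\mbox{ has degree at most }L,\ \E g^2\leq1\big\}\to0.
\]
Equivalently, $\E Y\to y$ and $\E(Y^{[i]})^2\to0$ for every fixed $i\geq1$.

\begin{proposition}\label{Prop_tame}
For every tree $T$ the sequence $Y_T=\avg_\ph D_{\ph T}F(\G)$ is tame.
\end{proposition}

\noindent
We denote the limit of $Y_T$ by $\gamma_T$.
Further, let $\aut(T)$ be the number of permutations of the variables that fix $T$, and put
\[
X_T=\sum_{H\subset\cA,\ H\cong T}\ \prod_{a\in H}(\G(a)-p),\qquad\lambda_T=\frac{(\alpha2^{-k})^{|T|}}{\aut(T)}.
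\]
Then $\E X_T^2\sim\lambda_Tn$. Sums over $T$ range over isomorphism classes of trees.

\begin{proposition}\label{Prop_trees}
For any finite family of non-isomorphic trees, the variables $X_T/\sqrt n$ converge jointly to independent centred Gaussians with variances $\lambda_T$.
\end{proposition}

\noindent
Propositions~\ref{Prop_tame} and~\ref{Prop_trees} are proved in Section~\ref{Sec_trees}.
We now deduce Theorem~\ref{Thm_main}, beginning with the analysis of the variance.

\begin{lemma}\label{Lem_var}
There is a constant $C$ such that for every $L\geq1$
\[
F(\G)-\E F(\G)=\sum_{|T|\leq L}\gamma_TX_T+\cR_L,\qquad\limsup_{n\to\infty}\frac{\E\cR_L^2}n\leq\frac CL.
\]
Moreover, $\sum_T\lambda_T\gamma_T^2\leq C$.
\end{lemma}
\begin{proof}
By (\ref{eqcost}), (\ref{eqlevels}) and Proposition~\ref{Prop_hard}(iii) we have $\sum_ii\E(F^{[i]})^2\leq Cn$.
So $\Var F\leq Cn$, and the terms with $|H|>L$ contribute at most $Cn/L$ to the variance.

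The remaining $H$ fall into boundedly many isomorphism classes.
If $g$ is invariant under permutations of the variables, then the class of $H$ contributes
\begin{equation}\label{eqclass}
\Theta(n^{\chi(H)})\,(\E D_Hg)^2
\end{equation}
to $\Var g$. In particular, for every fixed non-empty $H$,
\begin{equation}\label{eqapriori}
\E D_HF=O(n^{(1-\chi(H))/2}).
\end{equation}
We distinguish three cases.

\smallskip\noindent{\bf Case 1: $H$ is a tree $T$.}
The terms of this class add up to $\E[Y_T]X_T$, and $\E Y_T\to\gamma_T$.

\smallskip\noindent{\bf Case 2: no component of $H$ is a tree.}
Then $\chi(H)\leq0$ and $|D_HF|\leq2^{|H|}\beta_n$. So the class contributes $O(\beta_n^2)=o(n)$.

\smallskip\noindent{\bf Case 3: $H$ is the disjoint union of a tree $T$ and a non-empty formula $H'$.}
Since $Y_T$ is tame and $\chi(H')=\chi(H)-1$, formula (\ref{eqclass}) with $g=Y_T$ gives
\[\avg_\ph\E D_{H'+\ph T}F=\E D_{H'}Y_T=o(n^{(1-\chi(H))/2}).\]
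If $\ph T$ is disjoint from $H'$, then the summand on the left equals $\E D_HF$.
The fraction of $\ph$ for which $\ph T$ shares exactly $j\geq1$ variables with $H'$ is $O(n^{-j})$, and for these $\chi(H'+\ph T)=\chi(H)-j$.
By (\ref{eqapriori}) they contribute $O(n^{(1-\chi(H)-j)/2})$ to the average.
Hence $\E D_HF=o(n^{(1-\chi(H))/2})$, and the class of $H$ contributes $o(n)$.

\smallskip
This proves the first assertion. The second follows from Case~1 and $\Var F\leq Cn$.
\end{proof}

By the symmetry of the signs, all trees with a single clause have the same coefficient, say $\gamma_1$. Define
\begin{equation}\label{eqtau}
\tau^2=\sum_{T:\,|T|\geq2}\lambda_T\gamma_T^2<\infty.
\end{equation}

\begin{lemma}\label{Lem_pos}
We have $\tau>0$.
\end{lemma}
\begin{proof}
The cost of a clause $a$ is at least $b\bck{\one\{a\mbox{ is violated}\}}_{\G}$.
Averaging over the signs of $a$, we get $\gamma_1\leq-2^{-k}$.
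Let $T_j$ consist of $j$ clauses that share one literal $\ell$ and are otherwise disjoint.
Every non-empty subset of $T_j$ is a tree, and $F(\G+T_j)-F(\G)=\sum_{\emptyset\neq T\subset T_j}D_TF(\G)$.
Thus $\tau=0$ would imply
\[\E[F(\G)-F(\G+T_j)]\to-j\gamma_1\geq j2^{-k}.\]
But $F(\G)-F(\G+T_j)$ is at most $-\ln\mu_{\G}(\ell)$ and at most $j\beta_n$.
Hence it is at most $h_\ell+j\beta_n\one\{h_\ell=\beta_n\}$.
By symmetry and Proposition~\ref{Prop_hard}(iii), the expectation of this bound is at most $C+o(1)$ with $C$ independent of $j$.
For large $j$ we have a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_main} and Corollary~\ref{Cor_main}]
Let $e_n=\E F(\G)$.
We have $\sum_{|T|=1}X_T=|\G|-\alpha n$, and $\ln Z(\G)-F(\G)\to0$ in probability by Proposition~\ref{Prop_hard}(ii).
Therefore Lemma~\ref{Lem_var} and Proposition~\ref{Prop_trees} show, upon letting $n\to\infty$ and then $L\to\infty$, that
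\[
\Big(\frac{\ln Z(\G)-e_n}{\sqrt n},\frac{|\G|-\alpha n}{\sqrt n}\Big)\longrightarrow(\gamma_1W_1+W_2,\,W_1)
\]
in distribution. Here $W_1,W_2$ are independent centred Gaussians with variances $\alpha$ and $\tau^2$.
Given $|\G|=m'$, the formula $\G$ is distributed as $\PHI_{n,m'}$, and adding clauses cannot increase $Z$.
So for any real $z$ and any $\eps>0$,
\begin{align*}
\pr[\ln Z(\PHI)\leq e_n+z\sqrt n]&\leq\pr\big[\ln Z(\G)\leq e_n+z\sqrt n\ \big|\ m\leq|\G|\leq m+\eps\sqrt n\big]\\
&\to\pr[\gamma_1W_1+W_2\leq z\mid0\leq W_1\leq\eps].
\end{align*}
Conditioning on $m-\eps\sqrt n\leq|\G|\leq m$ instead gives the analogous lower bound.
Letting $\eps\to0$, we see that $(\ln Z(\PHI)-e_n)/\sqrt n$ converges to $W_2$ in distribution.
As $\tau>0$, it follows that $z_n=e_n+o(\sqrt n)$, which proves the theorem.
The corollary follows from Proposition~\ref{Prop_hard}(i).
\end{proof}

\section{Interpolation}\label{Sec_int}

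\noindent{\em In this section $\beta\geq1$ is fixed as $n\to\infty$.}

\subsection{Two comparison lemmas}
For $u\geq0$ and a probability distribution $P$ on a finite set $V$ of variables, let $\HH(u,P)$ consist of $\Po(u)$ independent clauses of length $k$.
Their literals are independent, each with a variable drawn from $P$ and a uniform sign.
If $P$ is uniform on $\{x_1,\ldots,x_n\}$, then $\HH(\alpha n,P)$ and $\G$ can be coupled to differ in $O(1)$ clauses in expectation.
The following lemma is the usual interpolation bound~\cite{FL,PT,BGT}.

\begin{lemma}\label{Lem_int}
Let $w:\{\pm1\}^V\to(0,\infty)$, let $u=\sum_iu_i>0$ and let $P=\sum_i(u_i/u)P_i$.
If the formulas $\HH(u_i,P_i)$ are independent, then
\[
\E\ln\sum_\sigma w(\sigma)w_{\beta,\HH(u,P)}(\sigma)\geq\E\ln\sum_\sigma w(\sigma)\prod_iw_{\beta,\HH(u_i,P_i)}(\sigma).
\]
\end{lemma}
\begin{proof}
For $t\in[0,1]$ consider the formula $\HH(tu,P)+\sum_i\HH((1-t)u_i,P_i)$, and the Gibbs measure that it defines together with $w$.
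Given independent samples $\sigma^1,\ldots,\sigma^r$ from this measure, let $Q_{r,i}$ be the probability that a literal with variable from $P_i$ and a uniform sign is false under all of them.
By {\bf P1} and the series for $\ln(1-z)$, the derivative in $t$ of the expected logarithm of the partition function is
\[
u\sum_{r\geq1}\frac{b^r}r\E\bck{\sum_i\frac{u_i}uQ_{r,i}^k-\Big(\sum_i\frac{u_i}uQ_{r,i}\Big)^k}.
\]
This is non-negative by convexity.
\end{proof}

The next lemma bounds the cost of a clause uniformly in $\beta$, provided that we may first perturb the formula slightly.

\begin{lemma}\label{Lem_slope}
There is $C_0=C_0(k,\alpha)$ such that for all $\beta\geq1$, all $\eps>0$ and all large $n$ there is a deterministic formula $\Xi$ with $|\Xi|\leq\eps n$ and
\[\E[F_\beta(\G+\Xi)-F_\beta(\G+\Xi+a)]\leq C_0,\]
where $a$ consists of $k$ independent uniformly random literals.
\end{lemma}
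\begin{proof}
Let $\zeta=\min\{1/(2k^2),(\asat-\alpha)/2\}$. We may assume that $\eps$ is small.
Mark each variable independently with probability $\eps$, and let $U$ be the set of marked variables.
For $u,t\geq0$ consider the Poisson formula in which each $k$-tuple of literals has intensity
\[n(2n)^{-k}\big(u+t\cdot\#\{\mbox{positions whose variable is marked}\}\big).\]
Let $\Psi(u,t)$ be the expectation of $F_\beta$ for this formula, including the average over $U$.
The formula consists of $\Po(un)$ uniform clauses together with the {\em own clauses} of the marked variables.
Namely, each marked $x$ has, for each of the $k$ positions, $\Po(t)$ own clauses that contain $x$ in that position and are otherwise uniform.

Let $c(x)\geq0$ be the average cost of adding a clause with $x$ in a random position. By {\bf P1},
\[-\partial_u\Psi=\sum_x\E c(x),\qquad-\partial_t\Psi=k\eps\sum_x\E[c(x)\mid x\in U].\]
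A marked variable $x$ has no own clauses with probability $e^{-kt}$, and on this event the formula has the same law as if $x$ were unmarked.
Hence $\E[c(x)\mid x\in U]\geq e^{-kt}\E[c(x)\mid x\notin U]$, and therefore $\E[c(x)\mid x\in U]\geq e^{-kt}\E c(x)$.
Thus $-\partial_t\Psi\geq k\eps e^{-kt}(-\partial_u\Psi)\geq0$.
Integrating along a straight segment, we obtain
\begin{equation}\label{eqpath}
\Psi(u,t)\leq\Psi(u+k\eps te^{-kt},0).
\end{equation}

Now condition on $U$ and apply Lemma~\ref{Lem_int} with $w=1$ to a formula of density $\alpha+\zeta$ on $U$ and a formula of density $\alpha$ on its complement.
In the merged formula a tuple with $i$ marked positions has intensity
\[
n(2n)^{-k}\Big(1+\frac{\zeta|U|}{\alpha n}\Big)^{1-k}\alpha\Big(1+\frac\zeta\alpha\Big)^i\geq n(2n)^{-k}\Big(1+\frac{\zeta|U|}{\alpha n}\Big)^{1-k}(\alpha+i\zeta).
\]
Deleting clauses does not decrease $F_\beta$, and replacing $|U|$ by $\eps n$ affects $O(\sqrt n)$ clauses in expectation.
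So with $\omega=(1+\eps\zeta/\alpha)^{1-k}$ we get from (\ref{eqsat}) that
\[
n^{-1}\Psi(\omega\alpha,\omega\zeta)+o(1)\geq(1-\eps)f_\beta(\alpha)+\eps f_\beta(\alpha+\zeta)\geq f_\beta(\alpha)-\eps\ln2.
\]
Further, since $ke^{-k\zeta}\geq k-1/2$,
\[\omega\alpha+k\eps\omega\zeta e^{-k\omega\zeta}=\alpha+\eps\zeta\big(ke^{-k\zeta}-(k-1)\big)+O(\eps^2)\geq\alpha+\eps\zeta/3.\]
Hence (\ref{eqpath}) yields $f_\beta(\alpha+\eps\zeta/3)\geq f_\beta(\alpha)-\eps\ln2$.

Finally, add $\lfloor\eps\zeta n/3\rfloor$ independent copies of $a$ to $\G$ one at a time.
Their total expected cost is at most $\eps n\ln2+o(n)$, so one of them has expected cost at most $C_0=3/\zeta$.
Take for $\Xi$ a suitable realisation of the preceding ones.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop_pattern}}
Lemma~\ref{Lem_int} does not apply to the weight $e^{\theta N}$ directly, because $N$ depends on the clauses.
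We therefore expose a subcritical part of $\G$ that carries a fixed fraction of the probes.

Let $d_*=k(k-1)\alpha$ and fix $\eps\in(0,1)$ with $k\eps d_*^2<1$.
Mark each variable independently with probability $\eps$, and let $U$ be the set of marked variables.
Let $B$ be the formula on $x_1,\ldots,x_n$ that consists of the clauses of $\G$ containing a marked variable.
For a connected formula $K$ with marks, possibly a single variable, let $\|K\|=v(K)+|K|$.
Let $n_K$ be the number of components of $B$ isomorphic to $K$.

\begin{claim}\label{Claim_profile}
There are numbers $\pi(K)\geq0$ with $\sum_K\|K\|\pi(K)<\infty$ and $\E\sum_K\|K\|\,|n_K/n-\pi(K)|\to0$.
\end{claim}
\begin{proof}
The exploration of $B$ from a given variable converges to the following branching process.
Each variable spawns $\Po(k\alpha)$ clauses, each clause has $k-1$ independently marked child variables, and clauses without a marked variable are discarded.
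A marked variable has on average $d_*$ children, $\eps d_*$ of them marked.
An unmarked variable has on average at most $\min\{1,(k-1)\eps\}d_*$ children.
So every variable has at most $k\eps d_*^2<1$ grandchildren on average, and the process is almost surely finite.

Explorations from two variables are asymptotically independent.
Hence $n_K/n\to\pi(K)$ in probability, where $\sum_Kv(K)\pi(K)=1$.
In particular, the expected fraction of variables in components with $\|K\|>R$ tends to $0$ as $n\to\infty$ and then $R\to\infty$.
The degrees have bounded second moments, so by Cauchy--Schwarz the same holds for the clauses.
The claim follows.
\end{proof}

Let $N^U$ be the part of the sum (\ref{eqN}) in which all variables of $\ph\Gamma$ are marked.
Such an embedding lies in one component of $B$, and $B$ determines whether $\ph(I)$ is isolated in $\G-\ph\Gamma$.
Let $N^R$ be the part of $N^U$ that comes from components with $\|K\|\leq R$.
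Then
\[N^R=\sum_KN_K,\qquad0\leq N_K\leq A_R,\]
where the sum ranges over the components of $B$, the function $N_K$ depends only on $K$ and on the truth values in $K$, and $A_R$ is a constant.
By Claim~\ref{Claim_profile}, {\bf P4} and Cauchy--Schwarz,
\begin{equation}\label{eqcut}
\E\max_\sigma(N^U(\sigma)-N^R(\sigma))\leq\delta_Rn+o(n),\qquad\mbox{where }\delta_R\to0\mbox{ as }R\to\infty.
\end{equation}
None of $\eps$, $A_R$, $\delta_R$ depends on $\beta$.

Fix $R$ and $\vartheta\in(0,1]$.
A {\em base} is a finite disjoint union $B'$ of connected formulas $K$ with marks, each carrying a label $\vartheta_K\in\{-\vartheta,0,\vartheta\}$.
Let $W$ be its set of unmarked variables, let $\alpha_0=\alpha(1-\eps)^{k-1}$, and let $\HH=\HH(\alpha_0|W|,P)$ with $P$ uniform on $W$.
(If $W$ is empty, so is $\HH$.) Define
\[
\Upsilon(B')=\E\ln\sum_\sigma w_{\beta,B'+\HH}(\sigma)\exp\Big(\sum_K\vartheta_KN_K(\sigma)\Big).
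\]
A {\em profile} is a non-negative function $\pi'$ on the isomorphism classes of labelled components with $\sum_K\|K\|\pi'(K)<\infty$.
A sequence of possibly random bases $B_n'$ {\em has profile} $\pi'$ if its component counts $n_K'$ satisfy $\E\sum_K\|K\|\,|n_K'/n-\pi'(K)|\to0$.

\begin{claim}\label{Claim_concave}
For each profile $\pi'$ there is a number $\Lambda(\pi')$ such that $n^{-1}\E\Upsilon(B_n')\to\Lambda(\pi')$ whenever $B_n'$ has profile $\pi'$.
Moreover, $2\Lambda((\pi'+\pi'')/2)\geq\Lambda(\pi')+\Lambda(\pi'')$ for any two profiles.
\end{claim}
\begin{proof}
Lemma~\ref{Lem_int} shows that $\Upsilon$ is superadditive under disjoint unions.
Further, deleting a component $K$ changes $\Upsilon$ by at most $C\|K\|$, where $C=C(k,\alpha,\beta,R)$.
Indeed, the formulas $\HH$ before and after the deletion can be coupled to differ in at most $2k\alpha_0v(K)$ clauses in expectation.
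Each of these costs at most $\beta$, and once $K$ is disconnected from the rest it contributes $O(\|K\|)$.

Let $B_n^*$ have $\lfloor n\pi'(K)\rfloor$ components of each type $K$.
By dominated convergence,
\[d_n=\sum_K\|K\|\big(\pi'(K)-\lfloor n\pi'(K)\rfloor/n\big)\to0.\]
Comparing $B_n^*$ with $\lfloor n/j\rfloor$ disjoint copies of $B_j^*$, we find
$\liminf_n\Upsilon(B_n^*)/n\geq\Upsilon(B_j^*)/j-Cd_j$ for every $j$.
Hence the bounded sequence $\Upsilon(B_n^*)/n$ converges.
By the deletion bound, every sequence with profile $\pi'$ has the same limit.
The final inequality is superadditivity, applied to the union of two bases with profiles $\pi'$ and $\pi''$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_pattern}]
For $t\in\{-\vartheta,0,\vartheta\}$ let $\pi^t$ be the profile from Claim~\ref{Claim_profile} with all labels equal to $t$.
Given $U$ and $B$, the remaining clauses of $\G$ form a Poisson formula on the unmarked variables.
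It can be coupled with $\HH$ so that the two differ in $O(\sqrt n)$ clauses in expectation. Therefore
\begin{equation}\label{eqLambda}
\frac1n\E\ln\sum_\sigma w_{\beta,\G}(\sigma)e^{tN^R(\sigma)}\to\Lambda(\pi^t),\qquad\Lambda(\pi^0)=f_\beta(\alpha).
\end{equation}
Now give the components of $B$ independent uniform labels $\pm\vartheta$.
The resulting base has profile $(\pi^\vartheta+\pi^{-\vartheta})/2$.
There are at most $n$ components, so for any probability measure $\bck{\,\cdot\,}$ on assignments that does not depend on the labels, Jensen's inequality gives
\[
\E_{\mathrm{labels}}\ln\bck{\exp\sum_K\vartheta_KN_K}\leq\ln\bck{\prod_K\cosh(\vartheta N_K)}\leq\vartheta^2A_R^2n/2.
\]
Together with Claim~\ref{Claim_concave} this yields $\Lambda(\pi^\vartheta)+\Lambda(\pi^{-\vartheta})\leq2f_\beta(\alpha)+\vartheta^2A_R^2$.
Thus, with $c'=(\Lambda(\pi^\vartheta)-\Lambda(\pi^{-\vartheta}))/(2\vartheta)$,
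\begin{equation}\label{eqquad}
\Lambda(\pi^{\pm\vartheta})\mp\vartheta c'\leq f_\beta(\alpha)+\vartheta^2A_R^2/2.
\end{equation}

It remains to remove the marks. Put $\eps'=\eps^{v(\Gamma)}$.
Then $\E[N^U(\sigma)\mid\G]=\eps'N(\sigma)$ for every $\sigma$.
Since the logarithm of a sum of exponentials is convex, (\ref{eqcut})--(\ref{eqquad}) imply
\begin{align*}
\frac1n\E\ln\sum_\sigma w_{\beta,\G}(\sigma)e^{\pm\vartheta(\eps'N(\sigma)-c'n)}
&\leq\frac1n\E\ln\sum_\sigma w_{\beta,\G}(\sigma)e^{\pm\vartheta(N^U(\sigma)-c'n)}\\
&\leq f_\beta(\alpha)+\vartheta(\delta_R+\vartheta A_R^2/2)+o(1).
\end{align*}
Choose $R$ and then $\vartheta$ so that $\delta_R+\vartheta A_R^2/2\leq\eps'\delta$. These choices do not involve $\beta$.
The assertion follows with $\theta=\eps'\vartheta$ and $c=c'/\eps'$.
\end{proof}

We will apply the proposition as follows.
Let $L_\pm$ be the logarithm appearing in Proposition~\ref{Prop_pattern}, taken at a fixed inverse temperature $\beta_0$.
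For any $\beta\geq\beta_0$ and any formula $\Xi$ we have $w_{\beta,\G+\Xi}\leq w_{\beta_0,\G}$.
Hence, by Jensen's inequality, the Gibbs average at $\beta$ satisfies
\begin{equation}\label{eqJensen}
\pm\theta\big(\bck N_{\G+\Xi}-cn\big)\leq L_\pm-F_\beta(\G+\Xi).
\end{equation}
Here $N$ is still defined in terms of $\G$ alone.

\section{The marginals}\label{Sec_marg}

\noindent
In this section we prove Proposition~\ref{Prop_hard}.
The idea is that the statistics $N$ determine the distribution of the marginals even after we reweight the formula by a high power of $h_\ell$, because this weight hardly changes when a chain is attached.
Consequently, one extreme marginal does not make a second one likely.
On the other hand, a literal can have an extreme marginal only because of a clause in which $k-1\geq2$ other literals do.

\subsection{Chains}
For $\beta\in[1,\infty]$, with $b=1$ if $\beta=\infty$, define
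\[
t_0(\beta)=1,\qquad t_{j+1}(\beta)=1-b\,2^{2-k}\frac{t_j(\beta)}{1+t_j(\beta)},\qquad\rho_t(z)=\frac z{z+t(1-z)}.
\]
Then $t_j(\beta)\in[1/2,1]$, and $t_j(\beta)\to t_j(\infty)$ as $\beta\to\infty$.

\begin{claim}\label{Claim_chain}
Let $\Gamma$ be a probe with a chain of length $j$, and suppose that $\ph(I)$ is isolated in $\Phi$. Then
\[\mu_{\Phi+\ph\Gamma}(\ph(x))=\rho_{t_j(\beta)}\big(\mu_{\Phi+\ph S}(\ph(x))\big).\]
If $\Gamma$ is pendant, then $|h_\ell(\Phi+\ph\Gamma)-h_\ell(\Phi)|\leq|I|$ for every literal $\ell$.
\end{claim}
\begin{proof}
Sum the weight of the chain over the variables in $I$.
By induction on $j$, the result for $x$ false is $t_j(\beta)$ times the result for $x$ true. This gives the first assertion.

Each clause of the chain has at least two variables in $I$, so the chain is satisfied whenever at most one of these variables is false.
Hence attaching the chain multiplies both the partition function and its restriction to $\{\ell\mbox{ true}\}$ by factors in $[2^{-|I|},1]$.
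The second assertion follows.
\end{proof}

\begin{claim}\label{Claim_dense}
The constant $1$ and the functions $\rho_{t_j(\infty)}$, $j\geq1$, span a dense subspace of $C[0,1]$.
\end{claim}
\begin{proof}
The map $t_j\mapsto t_{j+1}$ is strictly decreasing, and $t_2<t_0$.
So $t_0>t_2>t_4>\cdots\geq1/2$.
Suppose that a finite signed measure $\nu$ on $[0,1]$ annihilates all the given functions.
Then $t\mapsto\int\rho_t\,d\nu$ is analytic for $\mathrm{Re}\,t>0$ and its zeros accumulate in this domain, so it vanishes identically.
Near $t=1$ we have $\rho_t(z)=\sum_{i\geq0}(1-t)^iz(1-z)^i$.
Thus $\nu$ annihilates all polynomials, and $\nu=0$.
\end{proof}

\subsection{Extreme marginals}
Call a pair $(\beta,\Xi)$, with $\Xi$ a deterministic formula, {\em $(\beta_0,\eta)$-admissible} if
\[
\beta_0\leq\beta\leq\beta_n,\qquad|\Xi|\leq\eta n,\qquad\E F_\beta(\G+\Xi)\geq n(f_\infty-\eta).
\]
Given such a pair, an integer $r\geq0$ and numbers $\kappa,s\geq1$, let
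\[
g_r(\G)=\avg_\ell\big(\kappa+h_\ell(\G+\Xi)\big)^r,\qquad q_s=\avg_\ell\one\{\mu_{\G+\Xi}(\ell)\leq e^{-s}\}.
\]
All estimates in this section are uniform over the admissible pairs.

\begin{claim}\label{Claim_reweight}
Let $\xi\in C[0,1]$, $r\geq1$ and $\delta>0$. There are $\kappa\geq1$ and $\eta>0$ such that for every sufficiently large $\beta_0$ there is a number $y$ with the following property.
For large $n$, all $(\beta_0,\eta)$-admissible pairs and $g\in\{g_0,g_r\}$,
\[\big|\E\big[g\cdot\big(\avg_i\xi(\mu_{\G+\Xi}(x_i))-y\big)\big]\big|\leq\delta\E g.\]
\end{claim}
\begin{proof}
The statement persists if we increase $\kappa$ or decrease $\eta$, as the proof will show.
So by Claim~\ref{Claim_dense} it suffices to treat $\xi=\rho_{t_j(\infty)}$.
Let $\Gamma$ be the pendant probe with a chain of length $j$, and let $\eps>0$ be small.
Implied constants below depend only on $k,\alpha,j$.

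Take $\theta$ from Proposition~\ref{Prop_pattern}, applied with $\eps$ in place of $\delta$.
Let $\eta\leq\theta\eps$, and let $\kappa$ be so large that $(1+|I|/\kappa)^r\leq1+\eps$.
Let $\beta_0$ be so large that $f_{\beta_0}(\alpha)\leq f_\infty+\theta\eps$ and $|t_j(\beta)-t_j(\infty)|\leq\eps$ for all $\beta\geq\beta_0$.
Let $c$ be the number that Proposition~\ref{Prop_pattern} provides for $\beta_0$.

An embedding with a freely dangling chain is determined up to $O(1)$ choices by any one variable of $\ph(I)$, because we can follow the chain from there.
Hence $N=O(n)$, and adding a clause changes $N(\sigma)$ by $O(1)$.
So {\bf P3} applies to $L_\pm$, and it also applies to $F_\beta(\G+\Xi)$.
Therefore (\ref{eqJensen}) shows that $|\bck N_{\G+\Xi}-cn|\leq5\eps n$ w.o.p.
Let $N'$ count only the embeddings for which $\ph(I)$ avoids the variables of $\Xi$. Then $N-N'=O(|\Xi|)=O(\eps n)$.
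Since $1\leq g\leq n^{O(r)}$, events of overwhelmingly small probability are negligible, and so
\begin{equation}\label{eqrew1}
\E[g\bck{N'}_{\G+\Xi}]=(c+O(\eps))\,n\E g.
\end{equation}
On the other hand, {\bf P1} and Claim~\ref{Claim_chain} give
\[
\E[g\bck{N'}_{\G+\Xi}]=p^{|\Gamma|}\sum_\ph\E\Big[g(\G+\ph\Gamma)\,\one\{\ph(I)\mbox{ is isolated in }\G+\Xi\}\,\rho_{t_j(\beta)}\big(\mu_{\G+\Xi}(\ph(x))\big)\Big].
\]
On the event in the indicator we have $g(\G+\ph\Gamma)=(1+O(\eps))g(\G)$, by Claim~\ref{Claim_chain} and the choice of $\kappa$.
Moreover, $\G+\Xi$ has $(e^{-k\alpha}+O(\eps))n$ isolated variables w.o.p.
We sum over the restriction of $\ph$ to $I$ and put $\lambda^*=(\alpha2^{-k})^{|\Gamma|}e^{-k\alpha|I|}$. This yields
\begin{equation}\label{eqrew2}
\E[g\bck{N'}_{\G+\Xi}]=\lambda^*n\E\big[g\avg_i\xi(\mu_{\G+\Xi}(x_i))\big]+O(\eps)\,n\E g.
\end{equation}
Comparing (\ref{eqrew1}) and (\ref{eqrew2}) proves the claim with $y=c/\lambda^*$.
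\end{proof}

\begin{lemma}\label{Lem_extreme}
For any $r\geq1$ and $\delta>0$ there are $s,\kappa,\beta_0\geq1$ and $\eta>0$ such that for large $n$ every $(\beta_0,\eta)$-admissible pair satisfies $\E[g_rq_s]\leq\delta\E g_r$.
\end{lemma}
\begin{proof}
With $C_0$ from Lemma~\ref{Lem_slope}, choose $s$ so large that $s'=s-1-\ln(k+1)$ is positive and $2(C_0/s')^{1/k}\leq\delta/3$.
Let $\xi:[0,1]\to[0,1]$ be continuous, equal to $1$ within distance $e^{-s}$ of $\{0,1\}$, and equal to $0$ at distance at least $e^{1-s}$ from $\{0,1\}$. Then
\[q_s\leq\avg_i\xi(\mu_{\G+\Xi}(x_i))\leq2q_{s-1}.\]
Apply Claim~\ref{Claim_reweight} with $\delta/3$ and with some $\beta_0\geq s$. It suffices to show that $y\leq2\delta/3$.

To this end we evaluate $y$ on one particular pair.
Let $\Xi$ be the formula from Lemma~\ref{Lem_slope} for $\beta=\beta_0$ and $\eps=\eta/(2\beta_0)$.
By (\ref{eqcost}) the pair $(\beta_0,\Xi)$ is admissible.
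If all $k$ literals of a clause have marginals at most $e^{1-s}$, then adding it multiplies the partition function by at most $e^{-\beta_0}+ke^{1-s}\leq e^{-s'}$.
Hence $s'\E[q_{s-1}^k]\leq C_0$ for this pair, and so $2\E q_{s-1}\leq\delta/3$.
Claim~\ref{Claim_reweight} with $g=g_0=1$ now gives $y\leq2\E q_{s-1}+\delta/3\leq2\delta/3$.
\end{proof}

\begin{lemma}\label{Lem_moments}
For any integer $r\geq1$ and any $\delta>0$ there are $C,\beta_0\geq1$ and $\eta>0$ such that the following holds for large $n$.
If $\beta_0\leq\beta\leq\beta_n$ and $\E F_\beta(\G)\geq n(f_\infty-\eta)$, then for every deterministic formula $\Xi$
\[
\avg_\ell\E[h_\ell(\G+\Xi)^r]\leq2^{|\Xi|}\Big(C+\frac{2k\beta^r}n\Big),\qquad\mbox{and}\qquad
\avg_{a\in\cA}\E|D_aF_\beta(\G)|^r\leq C+\frac{\delta\beta^r}n.
\]
\end{lemma}
\begin{proof}
For $j\geq0$ define
\[
M(j)=\max_{|\Xi|\leq j}\avg_\ell\E[h_\ell(\G+\Xi)^r],\qquad
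\hat M(j)=\max_{|\Xi|\leq j}\avg_{\ell,\ell'}\E\big[\min\{h_\ell(\G+\Xi),h_{\ell'}(\G+\Xi)\}^r\big].
\]
Let $M^*=\sup_j2^{-j}M(j)$, which is at most $\beta^r$. We bound $\hat M$ in terms of $M$, and then $M$ in terms of $\hat M$.

Let $d$ be a $\Po(k\alpha/2)$ variable, and put
\[A=2e^{k\alpha}\E[(d+1)^r2^d],\qquad\delta'=\min\{1/(2A),\delta/(4k)\}.\]
Apply Lemma~\ref{Lem_extreme} with $2^{-r}\delta'$ to obtain $s,\kappa,\beta_0,\eta'$, and let $\eta=\eta'/2$.
If $|\Xi|\leq r\log_2n$, then $(\beta,\Xi)$ is $(\beta_0,\eta')$-admissible, because $\beta|\Xi|=o(n)$.
Moreover,
\[\avg_{\ell,\ell'}\min\{h_\ell,h_{\ell'}\}^r\leq s^r+g_rq_s.\]
Hence $\hat M(j)\leq s^r+\delta'(\kappa^r+M(j))$ for $j\leq r\log_2n$. For larger $j$ we have $\hat M(j)\leq\beta^r\leq2^j$.
So with $C'=1+s^r+\delta'\kappa^r$,
\begin{equation}\label{eqMhat}
\hat M(j)\leq2^j(C'+\delta'M^*)\qquad\mbox{for all }j\geq0.
\end{equation}

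Conversely, let $|\Xi|\leq j$.
The literals whose variable occurs in $\Xi$ contribute at most $kj\beta^r/n$ to $\avg_\ell h_\ell^r$.
Consider any other literal $\ell$, with variable $x$.
Let $\G_x$ be $\G$ without the clauses that contain $x$.
Take the clauses of $\G$ that contain $\neg\ell$, in random order, and delete $\neg\ell$ from each of them to obtain $a_1,\ldots,a_d$.
Then $d$ has distribution $\Po(k\alpha/2)$.
Given $d$, the $a_i$ are independent uniform $(k-1)$-tuples of literals on distinct variables other than $x$, and they are independent of $\G_x$.

We have $Z_\beta(\G+\Xi)\leq Z_\beta(\G_x+\Xi)$.
Further, the assignments that make $\ell$ true contribute exactly $\frac12Z_\beta(\G_x+\Xi+a_1+\cdots+a_d)$ to $Z_\beta(\G+\Xi)$.
Hence, if $\Delta_i$ is the cost of adding $a_i$ to $\G_x+\Xi+a_1+\cdots+a_{i-1}$, then
\[
h_\ell(\G+\Xi)^r\leq\Big(\ln2+\sum_{i\leq d}\Delta_i\Big)^r\leq(d+1)^{r-1}\Big(1+\sum_{i\leq d}\Delta_i^r\Big).
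\]
Condition on $d$ and on $a_1,\ldots,a_{i-1}$.
Since $k\geq3$, the clause $a_i$ has at least two literals. The first two have density at most $2$ with respect to a uniform pair of literals.
Moreover, $\G_x$ is distributed as $\G$ given that $x$ is isolated, an event of probability $e^{-k\alpha}$.
Therefore (\ref{eqcost}) gives $\E[\Delta_i^r\mid d]\leq2e^{k\alpha}\hat M(j+d)$.
Combining these bounds with (\ref{eqMhat}), we obtain
\[M(j)\leq kj\beta^r/n+2^jA(1+C'+\delta'M^*).\]
As $A\delta'\leq1/2$, it follows that $M^*\leq2A(1+C')+2k\beta^r/n$. This is the first assertion.
For the second, (\ref{eqcost}) and (\ref{eqMhat}) show that $\avg_a\E|D_aF_\beta|^r\leq2\hat M(0)\leq2C'+2\delta'M^*$, and $4k\delta'\leq\delta$.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop_hard}}
Under the Gibbs measure of $\G+a$, the clause $a$ is violated with probability at most $\min\{1,\exp(|D_aF_\beta(\G)|-\beta)\}$.
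Hence, whenever Lemma~\ref{Lem_moments} applies, {\bf P1} and Markov's inequality give
\begin{equation}\label{eqviol}
-\frac{\partial}{\partial\beta}\E F_\beta(\G)=\E\bck{\mathrm{viol}_{\G}}_{\G}\leq\alpha n\big(e^{-\beta/2}+2^rC\beta^{-r}\big)+2^r\alpha\delta.
\end{equation}

To prove (i), take $C,\beta_0,\eta$ from Lemma~\ref{Lem_moments} with $r=4$ and $\delta=1$. Let $0<\eps<\eta/3$.
Choose a fixed $\beta_1\geq\beta_0$ such that
\[\alpha\int_{\beta_1}^\infty(e^{-\beta/2}+16C\beta^{-4})\,d\beta\leq\eps.\]
For large $n$ we have $\E F_{\beta_1}(\G)\geq n(f_\infty-\eps)$.
Now increase $\beta$ from $\beta_1$ to $\beta_n$.
As long as the hypothesis $\E F_\beta(\G)\geq n(f_\infty-\eta)$ holds, we may integrate (\ref{eqviol}) to obtain
\[\E F_\beta(\G)\geq n(f_\infty-2\eps)-16\alpha\beta_n\geq n(f_\infty-3\eps).\]
Since $3\eps<\eta$ and $\E F_\beta(\G)$ is continuous in $\beta$, the hypothesis never fails.
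Thus $\liminf\E F(\G)/n\geq f_\infty-3\eps$.
Conversely, $\limsup\E F(\G)/n\leq f_\beta(\alpha)$ for every fixed $\beta$. This proves (i).

By (i), Lemma~\ref{Lem_moments} applies at $\beta=\beta_n$ for any $r$ and $\delta$, once $n$ is large.
Taking $r=4$ gives (iii), because $\beta_n^4=o(n)$.
Taking $r=12$, we have $n\beta_n^{-12}\to0$, so (\ref{eqviol}) gives $\limsup\E\bck{\mathrm{viol}_{\G}}_{\G}\leq2^{12}\alpha\delta$ for every $\delta>0$.
Hence $\E\bck{\mathrm{viol}_{\G}}_{\G}\to0$.
Since $1\geq Z(\G)/Z_{\beta_n}(\G)\geq1-\bck{\mathrm{viol}_{\G}}_{\G}$, we obtain (ii). \qed

\section{Counting trees}\label{Sec_trees}

\noindent{\em In this section $\beta=\beta_n$.}

\subsection{Proof of Proposition~\ref{Prop_tame}}
Linear combinations of tame sequences are tame.
Further, $Y$ is tame if for every $\eps>0$ there is a tame $Y'$ with $\limsup\E(Y-Y')^2\leq\eps$.
Throughout, $g$ denotes a function of degree at most $L$ with $\E g^2\leq1$, and all error terms are uniform in $g$.
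We first note that inserting a tree hardly changes $g$.

\begin{claim}\label{Claim_smooth}
For every tree $T$ we have $\avg_\ph\E(g(\G+\ph T)-g(\G))^2=O(1/n)$.
\end{claim}
\begin{proof}
We have $g(\G+\ph T)-g(\G)=\sum_{\emptyset\neq S\subset T}D_{\ph S}g(\G)$.
By (\ref{eqlevels}),
\[\avg_\ph\E(D_{\ph S}g)^2=O(n^{-v(S)}p^{-|S|}L^{|S|})=O(n^{-\chi(S)}),\]
and $\chi(S)\geq1$ because $S$ is a non-empty forest.
\end{proof}

\begin{claim}\label{Claim_LLN}
For every probe, $\bck N_{\G}/n$ converges in $L^2$ to a constant.
\end{claim}
\begin{proof}
Given $\delta>0$, take $\theta$ from Proposition~\ref{Prop_pattern}.
Fix $\beta_0$ with $f_{\beta_0}(\alpha)\leq f_\infty+\theta\delta$, and let $c$ be the corresponding number.
Adding a clause $a$ changes $L_\pm$ by at most $\beta_0$ plus the number of embeddings of $\Gamma$ in $\G+a$ that meet a variable of $a$.
So $\Var L_\pm=O(n)$ by {\bf P2} and {\bf P4}.
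Moreover, $F(\G)/n\to f_\infty$ in probability, by {\bf P3} and Proposition~\ref{Prop_hard}(i).
Hence (\ref{eqJensen}) shows that $|\bck N_{\G}/n-c|\leq3\delta$ w.h.p.
As $\delta$ is arbitrary, $\bck N_{\G}/n$ converges in probability to a constant.
It is bounded by $n^{-1}$ times the number of embeddings of $\Gamma$, which converges in $L^2$ by {\bf P4}. The claim follows.
\end{proof}

\begin{lemma}\label{Lem_marg}
Let $S$ be a forest, let $x$ be one of its variables and let $\xi\in C[0,1]$.
Then $Y_{S,\xi}=\avg_\ph\xi(\mu_{\G+\ph S}(\ph(x)))$ is tame.
\end{lemma}
\begin{proof}
Suppose first that $S$ is connected.
By Claim~\ref{Claim_dense} we may assume that $\xi=\rho_{t_j(\infty)}$.
Let $\Gamma$ be the probe obtained by attaching a chain of length $j$ at $x$. By {\bf P1} and Claim~\ref{Claim_chain},
\[
\E[g\bck N_{\G}]=p^{|\Gamma|}\sum_\ph\E\Big[g(\G+\ph\Gamma)\,\one\{\ph(I)\mbox{ is isolated in }\G\}\,\rho_{t_j(\beta_n)}\big(\mu_{\G+\ph S}(\ph(x))\big)\Big].
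\]
Here $p^{|\Gamma|}n^{v(\Gamma)}\sim(\alpha2^{-k})^{|\Gamma|}n$.
So by Claim~\ref{Claim_smooth} we may replace $g(\G+\ph\Gamma)$ by $g(\G)$, with an error of $O(\sqrt n)$.
Next we sum over the restriction of $\ph$ to $I$.
The fraction of isolated variables tends to $e^{-k\alpha}$ in $L^2$, and $\rho_{t_j(\beta_n)}\to\xi$ uniformly. Hence
\[n^{-1}\E[g\bck N_{\G}]=(\alpha2^{-k})^{|\Gamma|}e^{-k\alpha|I|}\,\E[gY_{S,\xi}]+o(1).\]
By Claim~\ref{Claim_LLN} the left side equals a constant times $\E g$, up to $o(1)$. Thus $Y_{S,\xi}$ is tame.

For general $S$ we add the other components one at a time. Isolated variables other than $x$ are irrelevant.
Up to $O(1/n)$ we may place the components independently.
So it suffices to show that if $Y$ is uniformly bounded and tame and $T$ is a tree, then $\avg_\ph Y(\G+\ph T)$ is tame.
Let $X$ be the number of embeddings of $T$ in $\G$. By Claim~\ref{Claim_smooth}, {\bf P1} and {\bf P4},
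\begin{align*}
\E[g(\G)\avg_\ph Y(\G+\ph T)]&=\avg_\ph\E[g(\G+\ph T)Y(\G+\ph T)]+o(1)\\
&=\E[g(\G)Y(\G)X/\E X]+o(1)=\E[g(\G)Y(\G)]+o(1),
\end{align*}
as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_tame}]
We have $D_{\ph T}F(\G)=\sum_{S\subset T}(-1)^{|T|-|S|}(F(\G+\ph S)-F(\G))$.
So it suffices to show that $\avg_\ph[F(\G)-F(\G+\ph S)]$ is tame for every forest $S$.

Order the clauses $a_1,a_2,\ldots$ of $S$ so that each $a_i$ has a literal $\ell_i$ whose variable occurs in no earlier clause.
Let $\Phi_i=\G+\ph(a_1+\cdots+a_i)$ and $\Delta_i=F(\Phi_{i-1})-F(\Phi_i)$.
It is enough to show that each $\avg_\ph\Delta_i$ is tame.
The assignments that make $\ph\ell_i$ true have the same total weight in $\Phi_{i-1}$ and in $\Phi_i$. Hence
\[\Delta_i=\ln\mu_{\Phi_i}(\ph\ell_i)-\ln\mu_{\Phi_{i-1}}(\ph\ell_i).\]
For fixed $s>0$, obtain $\Delta_i^{(s)}$ by replacing $\ln z$ with $\ln\max\{z,e^{-s}\}$ in both terms.
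By Lemma~\ref{Lem_marg}, $\avg_\ph\Delta_i^{(s)}$ is tame.

Put $h=h_{\ph\ell_i}(\Phi_{i-1})$.
Then $0\leq\Delta_i^{(s)}\leq\Delta_i\leq h$, and for large $n$ we have $\Delta_i^{(s)}=\Delta_i$ unless $h>s$.
Given the images of the earlier clauses, $\ph\ell_i$ has bounded density with respect to a uniform literal.
So Proposition~\ref{Prop_hard}(iii) gives $\avg_\ph\E h^4=O(1)$. Therefore
\[\E\big(\avg_\ph\Delta_i-\avg_\ph\Delta_i^{(s)}\big)^2\leq\avg_\ph\E[h^2\one\{h>s\}]=O(s^{-2}).\]
Letting $s\to\infty$ completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop_trees}}
This is the standard moment computation, cf.~\cite{Janson}.
Let $T_1,\ldots,T_r$ be trees, and expand $\E\prod_iX_{T_i}$ as a sum over $r$-tuples of copies.
A term vanishes unless every clause in the union $H$ of the copies is covered at least twice.
All central moments of $\Po(p)$ of order at least two are $(1+O(p))p$. So a non-vanishing term equals $(1+o(1))p^{|H|}$.
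Thus the tuples whose union is isomorphic to $H$ contribute $O(n^{\chi(H)})$.

Each component of $H$ contains at least two of the copies, so $\chi(H)\leq r/2$.
Equality forces the copies to form $r/2$ pairs of identical trees, with different pairs vertex-disjoint.
Hence $n^{-r/2}\E\prod_iX_{T_i}$ converges to the sum, over all pairings of $\{1,\ldots,r\}$, of the product over the pairs $\{i,j\}$ of $\one\{T_i\cong T_j\}\lambda_{T_i}$.
These are the mixed moments of independent centred Gaussians with variances $\lambda_T$, and the assertion follows by the method of moments. \qed

\end{document}
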